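\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theor}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{defn}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ai}{\Q_{p\to\infty}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GU}{G_{\mathcal{U}}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
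\newcommand{\bS}{\mathbf{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\per}{\widehat{per}}
\newcommand{\za}{\zeta^{\mathfrak a}}
\newcommand{\Ha}{H^{\mathfrak a}}
\newcommand{\dens}{\overline{\delta}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Independence of multiple harmonic sums]{Independence of multiple harmonic sums and the completed finite period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The completed finite period map takes a Laurent series of motivic multiple zeta values to a prime-indexed family of $p$-adic numbers, read modulo arbitrarily high powers of $p$. Rosen conjectured that this map is injective, and his Galois theory of supercongruences rests on the conjecture. We prove injectivity on the dense subalgebra spanned by the motivic multiple harmonic sums, by showing that the sums $H_{p-1}(\bs)$ are linearly independent over the field of Laurent series in $p$. It follows unconditionally that the unipotent motivic Galois group acts on their span. The main step is an analogue of the Siegel--Shidlovskii theorem for the $p$-th coefficients of arbitrary $G$-functions over $\Q$.
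\end{abstract}
\maketitle

\section{Introduction}

\subsection{Supercongruences}
To a composition $\bs=(s_1,\ldots,s_k)$, of weight $|\bs|=s_1+\ldots+s_k$ and depth $k$, one attaches the \emph{multiple harmonic sums}
\[
H_N(\bs):=\sum_{N\geq n_1>\ldots>n_k\geq1}\frac{1}{n_1^{s_1}\cdots n_k^{s_k}},\qquad H_N(\varnothing):=1.
\]
When $N=p-1$ with $p$ a large prime, these numbers satisfy many congruences modulo powers of $p$, such as
\[
H_{p-1}(1)\equiv0\mod p^2,\qquad 2H_{p-1}(1)+pH_{p-1}(2)\equiv0\mod p^4.
\]
The modulus can be raised at will by bringing in more compositions. For instance, one can truncate the identity
\begin{equation}\label{infrel}
\sum_{j\geq1}(-p)^jH_{p-1}(\underbrace{1,\ldots,1}_j)=0\qquad(p\text{ odd}).
\end{equation}
This paper shows that more compositions are always needed: no non-trivial linear congruence among finitely many of the sums holds modulo every power of $p$.

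Statements of this kind are expressed in the ring
\[
\Ai:=\frac{\{(z_p)\in\prod_p\Q_p: v_p(z_p)\text{ is bounded below}\}}{\{(z_p)\in\prod_p\Q_p: v_p(z_p)\to\infty\}}.
\]
An element vanishes exactly when, for every $N$, it is congruent to $0$ modulo $p^N$ for all large $p$. The ring is an algebra over the field
\[
K:=\Q((T)),
\]
with $T$ acting as $\p:=(p)$. Concretely, $f(\p)$ is represented by evaluating at $p$ the truncation of $f$ modulo $T^{N(p)}$, where $N(p)\to\infty$ so slowly that the truncation has $p$-integral coefficients.

\subsection{The period conjecture}
Let $\cA$ be the algebra of motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$, spanned by classes $\za(\bs)$. Rosen \cite{Ros} defined the \emph{completed finite period map}
\[
\per:\cA((T))\to\Ai,\qquad \za(\bs)\mapsto(\zeta_p(\bs)),\quad T\mapsto\p,
\]
where $\zeta_p(\bs)$ is the $p$-adic multiple zeta value. Its image, the \emph{MHS algebra}, contains many elementary quantities, among them the binomial coefficients $\binom{rp}{p}$ and the Ap\'ery numbers $a_p=\sum_k\binom pk^2\binom{p+k}k^2$. By a formula of Jarossay (\cite{Jar}, see \cite[\S2.1]{Ros}), the element $(H_{p-1}(\bs))$ is the image of the \emph{motivic multiple harmonic sum}
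\begin{multline}\label{motmhs}
\Ha(\bs):=\sum_{i=0}^k(-1)^{s_1+\ldots+s_i}\sum_{\ell_1,\ldots,\ell_i\geq0}\ \prod_{j=1}^i\binom{s_j+\ell_j-1}{\ell_j}\\
\times\za(s_i+\ell_i,\ldots,s_1+\ell_1)\,\za(s_{i+1},\ldots,s_k)\,T^{\ell_1+\ldots+\ell_i}.
\end{multline}
We write $\cB\subset\cA((T))$ for the $K$-span of the $\Ha(\bs)$. By results of Jarossay and Yasuda, $\cB$ is a subalgebra and is $T$-adically dense (see \cite[\S3 and \S6.3]{Ros}).

Rosen's period conjecture asserts that $\per$ is injective, and more precisely that it is strictly compatible with the filtrations by powers of $T$ and of $p$. Injectivity is what is needed to carry the motivic Galois action over to $\Ai$.

\subsection{Earlier work}
The filtered form of the conjecture is the injectivity statement in the motivic version of the Kaneko--Zagier conjecture \cite{KZ}, which concerns the sums $H_{p-1}(\bs)$ modulo $p$. Until very recently, no such sum of positive weight was known to be non-zero modulo $p$ for infinitely many $p$. Matsusaka \cite{Mat} proved that at least one of the Bernoulli numbers $B_{p-3}$, $B_{p-5}$ is non-zero modulo $p$ infinitely often. Bachmann \cite{Bac} obtained this for $B_{p-3}$, and a positive proportion of primes is reached in \cite{Qua}. These are non-vanishing theorems in small weight. Transcendence modulo large primes has been proved for sequences of other kinds, see \cite{LZ,MS}. To our knowledge, no element of the MHS algebra was known to be transcendental over $K$. For complex periods, the algebraic independence of the odd zeta values has just been announced \cite{OAI}. We do not use that work.

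\subsection{Results}
The following result is contained in Theorem \ref{thmhs} below.

\begin{theor}\label{thA}
The elements $(H_{p-1}(\bs))\in\Ai$, where $\bs$ runs over all compositions including the empty one, are linearly independent over $K$. Hence $\per$ is injective on the dense subalgebra $\cB\subset\cA((T))$.
\end{theor}

So every polynomial relation over $K$ among these elements follows from the series shuffle product, and each of them of positive weight is transcendental over $K$. We also show that $\binom{2p}p,\binom{3p}p,\ldots$ are algebraically independent over the algebra they span, and that $(a_p)$ is transcendental over $K$.

Let $\GU$ be the unipotent radical of the motivic Galois group of mixed Tate motives over $\Z$. The next result is proved in Section \ref{secgalois}.

\begin{theor}\label{thB}
The algebra $\cB$ is stable under $\GU(\Q)$. There is a unique action of $\GU(\Q)$ on the $K$-span of the $(H_{p-1}(\bs))$ for which $\per|_{\cB}$ is equivariant. It is a faithful action by $K$-algebra automorphisms.
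\end{theor}

Theorem \ref{thA} is a special case of a theorem about linear recurrences. We say that a finite family of rational numbers has \emph{size at most $h$} if there is a positive integer $d\leq e^h$ such that $dz\in\Z$ and $|dz|\leq e^h$ for every member $z$. The size of a family of matrices or polynomials is that of their entries or coefficients.

\begin{defn}
A \emph{$G$-sequence} is a sequence $u(n)$ of rational numbers which satisfies a non-trivial linear recurrence with coefficients in $\Q[n]$, and for which $u(1),\ldots,u(n)$ has size $O(n)$.
\end{defn}

These are the coefficient sequences of Siegel's $G$-functions over $\Q$, and they form a ring. We call sequences \emph{independent on progressions} if no non-trivial $\Q[n]$-linear combination of them vanishes on an infinite arithmetic progression. For an infinite set $\cP$ of primes, define $\Q_{\cP\to\infty}$ in the same way as $\Ai$, using only the primes in $\cP$. We measure sets of primes by their upper logarithmic density
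\[
\dens(\cP):=\limsup_{Z\to\infty}\frac1{\log Z}\sum_{p\in\cP,\ p\leq Z}\frac{\log p}p.
\]

\begin{theor}\label{thC}
Let $u_1,\ldots,u_m$ be $G$-sequences which are independent on progressions. Let $\cP$ be a set of primes with $\dens(\cP)>0$, on which the valuations $v_p(u_i(p))$ are bounded below. Then $(u_1(p)),\ldots,(u_m(p))\in\Q_{\cP\to\infty}$ are linearly independent over $K$.
\end{theor}

Applied to monomials, Theorem \ref{thC} gives the same statement for algebraic independence. It is thus an analogue of the Siegel--Shidlovskii theorem, with evaluation at $\p$ in place of evaluation at an algebraic point. The sequence $1+(-1)^n$ shows why progressions appear.

Here is a concrete consequence of the case $m=1$ (see Corollary \ref{corval}). Let $u$ be an integer sequence of at most exponential growth which satisfies a linear recurrence over $\Q[n]$ and vanishes on no infinite progression. Then
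\[
\dens\{p: p^N\mid u(p)\}\longrightarrow0\qquad\text{as }N\to\infty.
\]

We do not prove the whole period conjecture. Our results say nothing about infinite combinations such as the left side of \eqref{infrel}, which are what one uses to express a single value $\zeta_p(k)$. Nor do they give the exact power of $p$ at which a congruence fails.

\subsection{The method}
We follow the classical pattern of an auxiliary polynomial and a zero estimate \cite{Shi}. Suppose that a relation holds at the primes. Siegel's lemma gives a polynomial of degree $\Delta$ in $n$ which vanishes, for many integers $n\leq2X$, along a hypersurface determined by the relation. We expand it along a formal solution of the recurrence at a small integer $a$. The first non-zero coefficient is then divisible by all the primes $n-a$. Playing many primes against a height bound in this way is familiar from the theory of pseudo-polynomials \cite{PZ}, and it is also the principle of the determinant arguments in \cite{Mat,Bac}.

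In this form the argument fails by a constant factor, and we modify it in two ways. Let $w$ be large and put $\lambda=\log w$. First, we prescribe multiplicity about $X/n$ at each $n>X/w$. Second, we take $a$ divisible by the product $W$ of the primes up to $w$, as in the $W$-trick of additive number theory \cite{GT}, so that only integers $n$ prime to $W$ are needed. The divisibility then has logarithmic size $\gg X\lambda$, while the coefficient has size $O(X^2/\Delta+\Delta\lambda)$. The choice $\Delta\approx X/\sqrt\lambda$ gives a contradiction. Neither modification achieves this alone. Together they succeed because their gains multiply, while their costs only add.

Sections \ref{secrec} and \ref{secint} contain algebraic and arithmetic preliminaries. We prove Theorem \ref{thC} in Section \ref{secmain} and apply it in Sections \ref{secmhs} and \ref{secgalois}.

\section{Recurrences}\label{secrec}
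In this section we attach a torsor to a recurrence, and prove a zero estimate for its formal solutions.

\subsection{Admissible systems}
\begin{definition}
An \emph{admissible system} consists of a matrix $A\in\SL_r(\Q(x))$ whose finite poles are rational numbers, a positive integer $b$ exceeding these poles, and matrices $U(n)\in\SL_r(\Q)$ for $n\geq b$, such that
\[
U(n+1)=A(n)U(n)
\]
and the family $U(b),\ldots,U(n)$ has size $O(n)$.
\end{definition}

We are free to increase $b$. An example is the unipotent upper triangular matrix whose $(i,j)$ entry is $H_{n-1}(s_i,\ldots,s_{j-1})$. Direct sums of these suffice for Theorems \ref{thA} and \ref{thB}. In general we use the following lemma.

\begin{lemma}\label{lemadm}
Any finitely many $G$-sequences are, for large $n$, $\Q$-linear combinations of the entries of one admissible system.
\end{lemma}
\begin{proof}
We use three standard facts, due to Andr\'e, Chudnovsky and Katz (see \cite[\S3]{And}). The minimal differential operator of a $G$-function is a $G$-operator. A product of $G$-operators is a $G$-operator. A $G$-operator is Fuchsian with rational exponents, and its solutions in $\Q[[z]]$ are $G$-functions.

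By taking direct sums we reduce to a single sequence $u$, not eventually zero. Write the minimal operator of $\sum u(n)z^n$ as $\mathcal L=\sum_{i=0}^mz^iP_i(z\,d/dz)$ with $P_i\in\Q[x]$ and $P_0P_m\neq0$. The polynomials $P_0$ and $P_m$ are the indicial polynomials at $0$ and $\infty$, so they have the same degree and rational roots. Let $U(n)$ be a rational fundamental matrix, for large $n$, of the companion system of
\[
\sum_iP_i(n-i)u(n-i)=0.
\]
The generating series of an entry of $U$ is sent by $\mathcal L$ to a polynomial. It is therefore killed by a $G$-operator $(d/dz)^j\mathcal L$, and is a $G$-function. The sequence $\det U(n)^{-1}$ is a geometric sequence times a product of quotients $(\alpha)_n/(\beta)_n$ with $\alpha,\beta\in\Q$, up to a shift of $n$, so it is a $G$-sequence too. The system $U\oplus(\det U)^{-1}$ is admissible.
\end{proof}

\subsection{The torsor}
Fix an admissible system, and let $Y$ be an $r\times r$ matrix of variables. Let $I\subset\Q[x,Y]$ be the ideal of polynomials that vanish at $(n,U(n))$ for all large $n$. It defines a reduced subscheme $\cY\subset\Aff^1\times\SL_r$, whose coordinate ring has no $\Q[x]$-torsion. We increase $b$ so that $(n,U(n))\in\cY$ for all $n\geq b$. Write $\cY_x$ for the fibre over $x$. The map $\sigma(x,Y)=(x+1,A(x)Y)$ shifts our sequence of points, so
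\begin{equation}\label{shift}
A(x)\cY_x=\cY_{x+1}
\end{equation}
wherever $A$ is regular. The next two lemmas belong to the Galois theory of difference equations \cite{PS}. We include proofs because we need them over $\Q$.

\begin{lemma}\label{lemtors}
After increasing $b$, there exist a closed subgroup $G\subset\SL_r$ over $\Q$, an open set $B\subset\Aff^1_\Q$ containing all integers $n\geq b$, and matrices $\Omega_0=1,\Omega_1,\Omega_2,\ldots$ of regular functions on $B$, with the following properties.
\begin{enumerate}
\item $\cY$ is stable under right multiplication by $G$. If $(x,Y)$ and $(x,Y')$ are points of $\cY$ with values in a $\Q$-algebra, and $x$ is a point of $B$, then $Y^{-1}Y'$ is a point of $G$.
\item For $n\geq b$, the series
\[
E_n(\tau):=\sum_{i\geq0}\Omega_i(n)U(n)\tau^i
\]
satisfies $(n+\tau,E_n(\tau))\in\cY(\Q[[\tau]])$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{shift}, the variety $G:=U(n)^{-1}\cY_n$, with its reduced structure, does not depend on $n\geq b$. If $g\in G(\overline\Q)$, then all the points $(n,U(n)g)$ lie in $\cY$. By density $\cY g\subset\cY$, and hence $Gg\subset G$. So $G$ is a closed submonoid of $\SL_r$, and therefore a subgroup.

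The set of $x$ for which $\cY_x$ has two geometric points with $Y^{-1}Y'\notin G$ is constructible. It contains no integer $n\geq b$, so it is finite. The generic fibre of $\cY\times_{\Aff^1}\cY$ is reduced, since we are in characteristic zero. Thus the equations of $G$, evaluated at $Y^{-1}Y'$, vanish on this fibre, and so they vanish over a non-empty open set $B$. This proves (1).

Choose a point $S$ of the generic fibre of $\cY$ over a finite Galois extension of $\Q(x)$. Over this extension the fibre is $SG$. The derivation extending $d/dx$ by $Y\mapsto S'S^{-1}Y$ kills $S^{-1}Y$, so it preserves the ideal of the fibre. Averaging over the conjugates of $S$, we obtain a derivation $\partial$ of $\Q(x)[Y]$ which preserves $I\otimes\Q(x)$, with $\partial x=1$ and $\partial Y=\Omega(x)Y$. Remove the poles of $\Omega$ from $B$, and define $\Omega_i$ by $\partial^iY=i!\,\Omega_iY$. For $h\in I$, Taylor's formula gives
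\[
h(n+\tau,E_n(\tau))=\sum_i(\partial^ih)(n,U(n))\frac{\tau^i}{i!}=0.\qedhere
\]
\end{proof}

Let $K[\cY_T]$ be the coordinate ring of the fibre over the point $T\in\Aff^1(K)$. It is reduced.

\begin{lemma}\label{lemnzd}
Suppose $u_1,\ldots,u_m\in\Q[Y]$ are such that the sequences $u_i(U(n))$ are independent on progressions. If $f_1,\ldots,f_m\in K$ are not all zero, then $\sum f_iu_i$ is not a zero divisor in $K[\cY_T]$.
\end{lemma}
\begin{proof}
Let $\cY'$ be an irreducible component of $\cY$. It dominates $\Aff^1$. The rational points $(n,U(n))$ lying on it are dense in it, so it is geometrically irreducible. Some power $\sigma^j$ with $j\geq1$ preserves $\cY'$. Hence $\cY'$ contains the points of a whole progression, and the $u_i$ are linearly independent over $\Q(x)$ on $\cY'$.

The algebraic closure of $\Q(x)$ in $\Q(\cY')$ defines a geometrically connected cover of the $x$-line. Its branch locus in $\Aff^1$ is finite and invariant under $x\mapsto x+j$, hence empty. The cover is therefore trivial, and $\cY'_T$ is irreducible. Linear independence survives the extension of scalars from $\Q(x)$ to $K$. So $\sum f_iu_i$ is non-zero on every irreducible component of $\cY_T$.
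\end{proof}

\subsection{Formal solutions}
For integers $a\geq b$ we put
\[
M_a(T):=A(T+a-1)\cdots A(T+b),\qquad V_a(T):=M_a(T)E_b(T)\in\SL_r(\Q[[T]]).
\]
Then $V_{a+1}=A(a+T)V_a$ and $V_a(0)=U(a)$. For integers $t\geq0$ we have
\begin{equation}\label{Mval}
M_a(t)=U(a+t)U(b+t)^{-1}.
\end{equation}
The following zero estimate is a difference version of Shidlovskii's lemma.

\begin{lemma}\label{lemzero}
Let $W\geq1$ be an integer, and let $\Theta\in\GL_\nu(\Q(x))$ be such that $\Theta$ and $\Theta^{-1}$ are regular at all integers $\geq b$. There is a constant $c$ with the following property. Let $\bv_a\in\Q[[T]]^\nu$, for $a=Wb,W(b+1),\ldots$, be column vectors with $\bv_{a+W}=\Theta(a+T)\bv_a$. Let $\bq\in\Q[x]^\nu$ be a row vector of degree at most $\Delta$, and put $h_a=\bq(a+T)\bv_a$. If $h_{a'}(0)\neq0$ for some $a'$, then for every integer $D\geq1$ there is an index $a<W(b+D+\nu)$ with
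\[
\ord_Th_a\leq\frac{\nu\Delta+c}D.
\]
\end{lemma}
\begin{proof}
Define $\bq_i\in\Q(x)^\nu$ for $i\in\Z$ by $\bq_0=\bq$ and $\bq_{i+1}(x)=\bq_i(x+W)\Theta(x)$. If $a$ and $a+iW$ are both indices, then $\bq_i$ is regular at $a$ and $h_{a+iW}=\bq_i(a+T)\bv_a$.

Let $m\leq\nu$ be maximal such that $\bq_0,\ldots,\bq_{m-1}$ are linearly independent over $\Q(x)$. The semilinear bijection taking $\bq_i$ to $\bq_{i+1}$ maps their span into itself, hence onto itself. So the span contains every $\bq_i$. Let $\mu(x)$ be a non-zero $m\times m$ minor of these rows. Its numerator has degree at most $\nu\Delta+c$, where $c$ depends only on $\Theta$ and $W$. So among the first $D$ indices there is one, say $a$, at which $\mu$ has order at most $(\nu\Delta+c)/D$.

Write $a'=a+jW$. By Cramer's rule $\mu\bq_j=\sum_{i<m}\mu_i\bq_i$, with each $\mu_i$ regular at $a$. Therefore
\[
\mu(a+T)h_{a'}=\sum_{i<m}\mu_i(a+T)h_{a+iW}.
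\]
Since $h_{a'}$ is a unit, one of the $h_{a+iW}$ has order at most that of $\mu(a+T)$.
\end{proof}

\section{Integer-valued polynomials}\label{secint}
In this section we bound the denominators of Taylor coefficients. It will be essential that the bound depends only logarithmically on the order of the coefficient. We write $\|f\|$ for the sum of the absolute values of the coefficients of a polynomial $f$.

\begin{lemma}\label{lemden}
Fix integers $J\geq R\geq1$. For every sufficiently large $D$ there is a positive integer $d$ with
\[
\log d\leq RD\bigl(\log(J/R)+2\bigr)
\]
and the following property. If $f(z)$ is a product of at most $R$ integer-valued polynomials of degree at most $D$, then the coefficients of $1,z,\ldots,z^J$ in $df$ are integers.
\end{lemma}
\begin{proof}
Each factor is a $\Z$-linear combination of $1$ and the polynomials $\binom zn=\frac zn\prod_{0<i<n}(\frac zi-1)$ with $1\leq n\leq D$. So the exponent of a prime $\ell$ in the denominators in question is at most
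\[
\min\Bigl(J\Bigl\lfloor\frac{\log D}{\log\ell}\Bigr\rfloor,\ Rv_\ell(D!)\Bigr).
\]
Let $d$ be the integer with these exponents, and put $y=RD/J$. By the prime number theorem,
\[
\log d\leq J\pi(y)\log D+RD\sum_{y<\ell\leq D}\frac{\log\ell}{\ell-1}=RD\bigl(1+\log(J/R)+o(1)\bigr).\qedhere
\]
\end{proof}

We also note that, for every positive integer $c$,
\begin{equation}\label{ival}
c^{2n}\binom{x/c}{n}\ \text{ is an integer-valued polynomial in }x.
\end{equation}
At primes $\ell\nmid c$ this holds because $x/c\in\Z_\ell$, and at primes $\ell\mid c$ because $v_\ell(n!)\leq n$.

\begin{lemma}\label{lembranch}
There is a constant $C$, depending only on the admissible system, such that the following hold for all $a\geq b$.
\begin{enumerate}
\item $M_a\in\SL_r(\Z_p[[T]])$ for every prime $p>Ca$.
\item There is a polynomial $\kappa_a(T)$ with $\kappa_a(0)\neq0$, such that $\kappa_a$ and the entries of $\kappa_aM_a$ are integer-valued polynomials $f$ with $\deg f\leq Ca$ and $\|f\|\leq e^{Ca}$.
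\end{enumerate}
\end{lemma}
\begin{proof}
Let $\prod_i(x-\alpha_i)$ be a common denominator for $A$, with rational $\alpha_i<b$. If $p>Ca$ and $b\leq j<a$, then every $j-\alpha_i$ is a $p$-adic unit. This gives (1).

Let $c$ be a common denominator of the $\alpha_i$, and put
\[
q_a(T):=\prod_ic^{2(a-b)}\binom{T+a-1-\alpha_i}{a-b}.
\]
Then $q_a(0)\neq0$, and $q_a$ is integer-valued by \eqref{ival}. Both $q_a$ and $q_aM_a$ are polynomial, of degree at most some $n=O(a)$. By \eqref{Mval}, their values at $0,1,\ldots,n$ form a family of size $O(a)$. Let $\kappa_a$ be $q_a$ times the least common denominator of this family. A polynomial of degree at most $n$, whose values at $0,\ldots,n$ are integers bounded by $H$, has the form $\sum c_i\binom Ti$ with $c_i\in\Z$ and $|c_i|\leq2^iH$. Since $\|\binom Ti\|=1$, we obtain (2).
\end{proof}

\section{A Siegel--Shidlovskii theorem}\label{secmain}
In this section we prove the following theorem, and deduce Theorem \ref{thC} from it.

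\begin{theorem}\label{thmain}
Fix an admissible system and a set of primes $\cP$ with $\dens(\cP)>0$, on which the $p$-adic valuations of the entries of $U(p)$ are bounded below. If $F_0\in K[\cY_T]$ is not a zero divisor, then its value at $U(\p):=(U(p))$ is non-zero in $\Q_{\cP\to\infty}$.
\end{theorem}

We assume that $F_0(U(\p))=0$ and derive a contradiction.

\subsection{The relation}
Put $M(T)=A(T+b-1)\cdots A(T)$, so that $U(\p+b)=M(\p)U(\p)$. By Lemma \ref{lemtors},
\[
\gamma:=U(\p+b)^{-1}E_b(\p)\in G(\Q_{\cP\to\infty}).
\]
The map $g\mapsto M(T)^{-1}E_b(T)g^{-1}$ is an isomorphism from $G_K$ to $\cY_T$ which takes $\gamma$ to $U(\p)$. Pull back $F_0$ and multiply by a power of $T$. We obtain an element $F\in\Q[[T]]\otimes\Q[G]$, not a zero divisor in $K[G]$, with
\[
F(\gamma)=0.
\]

Represent $F$ by a polynomial in the matrix entries. Let $\Phi_L\subset\Q[[T]]$ be the $\Q$-span of the products of at most $L$ of its coefficients, and put
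\[
S_L:=\Phi_L\otimes\Q[G]_{\leq L}\subset K[G],\qquad\chi(L):=\dim_\Q S_L.
\]
Here $\Q[G]_{\leq L}$ is the image of the polynomials of degree at most $L$. Being a product of two Hilbert functions, $\chi(L)$ is a polynomial for large $L$. Fix $L_0\geq1$ with $F\in S_{L_0}$. Multiplication by $F$ is injective, so for $L$ large and $iL_0\leq L/2$ we have
\begin{equation}\label{codim}
\dim\bigl(S_L/F^iS_{L-iL_0}\bigr)=\chi(L)-\chi(L-iL_0)=O\bigl(i\chi(L)/L\bigr).
\end{equation}

\subsection{Parameters}
We take a large integer $w$, and then a number $X$ which is large in terms of $w$. Put
\begin{gather*}
\lambda=\log w,\qquad W=\prod_{\ell\leq w\text{ prime}}\ell,\qquad L=w^3,\qquad R=W^2,\\
D=\Bigl\lfloor\frac{X}{R\sqrt\lambda}\Bigr\rfloor,\qquad\Delta=RD\sim\frac X{\sqrt\lambda}.
\end{gather*}
Constants implied by $O$ and $\gg$ depend on the system and on $F$, but on neither $w$ nor $X$. Those implied by $O_w$ may depend on $w$. We have $w/2\leq\log W\leq2w$ and $\varphi(W)/W\leq1/\lambda$.

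Let $\rho=\dens(\cP)/2$. For each $w$ there are arbitrarily large $X$ with
\begin{equation}\label{manyprimes}
\sum_{p\in\cP,\ X/w<p\leq X}\frac{\log p}p\geq\rho\lambda,
\end{equation}
since otherwise summation over $X=w,w^2,\ldots$ would give $\dens(\cP)\leq\rho$. We consider only such $X$. Define
\[
\cN:=\{n\in\Z:X/w<n\leq2X,\ \gcd(n,W)=1\},\qquad k_n:=\lceil X/n\rceil.
\]
For $n\in\cN$ we have $k_n\leq\min(w,3X/n)$. Hence
\begin{equation}\label{sums}
\sum_{n\in\cN}k_n^2=O(wX),\qquad
\sum_{n\in\cN}nk_n^2\leq9X^2\Bigl(\frac{\varphi(W)}W\log(2w)+o(1)\Bigr)=O(X^2).
\end{equation}
In the second sum, the restriction to integers prime to $W$ has saved a factor $\lambda$.

\subsection{The auxiliary polynomial}
Let $d=\dim G$. Consider the points $(a,U(a))$ with $W\mid a$ and $a\geq Wb$. Their images under $1,\sigma,\ldots,\sigma^{W-1}$ are together dense in $\cY$, so the generic fibre of their closure has dimension $d$. We may therefore choose entries $y_1,\ldots,y_d$ of $Y$ such that no non-zero polynomial in $x,y_1,\ldots,y_d$ vanishes at all these points. We also choose a basis $(\phi_j)$ of $\Phi_L$ whose members have distinct orders in $T$. These choices do not depend on $X$.

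For the polynomials in $x$ of degree less than $\Delta$ we use a basis of Fel'dman's type (see \cite{Wal}):
\[
\beta_i(x):=\binom{x/W}D^{i_1}\binom{x/W}{i_0},\qquad i=i_1D+i_0,\quad0\leq i_0<D,\quad0\leq i_1<R.
\]
We look for a polynomial
\[
P(x,Y)=\sum_{i<\Delta}\sum_j\sum_{|\bmm|\leq L}c_{ij\bmm}\,\beta_i(x)\,\phi_j(T)\,y_1^{m_1}\cdots y_d^{m_d},\qquad c_{ij\bmm}\in\Z.
\]
With $g$ denoting the matrix of coordinate functions on $G$, write
\[
P(n+\tau,E_n(\tau)g)=\sum_{i\geq0}P_{n,i}\,\tau^i,\qquad P_{n,i}\in S_L.
\]

\begin{lemma}\label{lemsiegel}
There are integers $c_{ij\bmm}$, not all zero and of size $O(X\sqrt\lambda)$, such that
\begin{equation}\label{cond}
P_{n,i}\in F^{k_n-i}S_{L-(k_n-i)L_0}\qquad\text{for all }n\in\cN\text{ and }0\leq i<k_n.
\end{equation}
\end{lemma}
\begin{proof}
Put $\chi=\chi(L)$. Since $\dim\Q[G]_{\leq L}=O(L^d)$, the number of unknowns is $\gg\Delta\chi$. By \eqref{codim}, the conditions at $n$ amount to $O(k_n^2\chi/L)$ linear equations. They are obtained by applying to the $P_{n,i}$ certain linear forms on $S_L$, taken from a finite list depending only on $w$. By \eqref{sums} there are $O(X\chi/w^2)$ equations in all. For large $w$ this is less than half the number of unknowns.

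We now bound the coefficients of an equation at $n$. Only expansions modulo $\tau^w$ are involved. By \eqref{ival}, $W^{2\Delta}\beta_i(n+\tau)$ is a product of at most $R$ integer-valued polynomials in $\tau$ of degree at most $D$. For $i_0\leq D$ we have
\[
\Bigl\|\binom{(n+\tau)/W}{i_0}\Bigr\|\leq\frac{(3X)^D}{D!}\leq\Bigl(\frac{3eX}D\Bigr)^D=e^{O(wD)}.
\]
Lemma \ref{lemden} with $J=R$ now shows that the $\beta_i(n+\tau)$ modulo $\tau^w$ form a family of size $O(w\Delta)$. The monomials of degree at most $L$ in the entries of $E_n(\tau)g$, modulo $\tau^w$, form a family of size $O(Ln)+O_w(\log X)$. So after clearing denominators, the absolute values of the coefficients of an equation at $n$ have sum at most $\exp O(Ln+w\Delta)$.

We use Siegel's lemma in the following form, which is immediate from the box principle. Given $m$ homogeneous linear equations over $\Z$ in $N>m$ unknowns, with such sums bounded by $A_1,\ldots,A_m\geq1$, there is a non-zero integer solution bounded by $(A_1\cdots A_m)^{1/(N-m)}$. By \eqref{sums}, the logarithm of this bound is
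\[
O\Bigl(\frac1{\Delta L}\sum_{n\in\cN}k_n^2(Ln+w\Delta)\Bigr)=O\Bigl(\frac{X^2}\Delta+\frac{w^2X}L\Bigr)=O(X\sqrt\lambda).\qedhere
\]
\end{proof}

\subsection{A non-zero coefficient}
Fix $P$ as in Lemma \ref{lemsiegel}. For multiples $a\geq Wb$ of $W$, put
\[
h_a(T):=P(a+T,V_a(T))\in\Q[[T]].
\]
Let $t_0$ be the least order of a $\phi_j$ that occurs in $P$. Put
\[
\nu:=\binom{L+r^2}{r^2}\dim\Phi_L,\qquad J:=\nu R.
\]
These two numbers depend only on $w$, and
\begin{equation}\label{logJ}
\log(J/R)=O(\lambda),\qquad\log J=O(w).
\end{equation}

\begin{lemma}\label{lemxi}
There is a multiple $a$ of $W$, with $Wb\leq a\leq2WD\leq2X/W$, such that
\[
T^{-t_0}h_a=\xi T^t+(\text{higher terms}),\qquad\xi\neq0,\quad0\leq t\leq J.
\]
Moreover, the rational number $\kappa_a(0)^L\xi$ has size $O(X\sqrt\lambda)$.
\end{lemma}
\begin{proof}
Let $\bv_a$ be the vector of all products of a series $T^{-t_0}\phi_j$, where $\ord_T\phi_j\geq t_0$, with a monomial of degree at most $L$ in the entries of $V_a$. It has at most $\nu$ components. It satisfies a recurrence as in Lemma \ref{lemzero}, with $\Theta$ induced by $A(x+W-1)\cdots A(x)$. For given $w$ there are finitely many possibilities for $\Theta$. We have $T^{-t_0}h_a=\bq(a+T)\bv_a$ for a polynomial row $\bq$ of degree less than $\Delta$.

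As the $\phi_j$ have distinct orders, the constant term of $T^{-t_0}h_a$ is the value at $(a,U(a))$ of a fixed non-zero polynomial in $x,y_1,\ldots,y_d$. It is therefore non-zero for some $a$. Lemma \ref{lemzero} gives an index $a\leq2WD$ at which the order is at most $\nu R+O_w(1/D)$. For large $X$ this proves the first assertion.

The number $\kappa_a(0)^L\xi$ is the coefficient of $T^t$ in $\kappa_a^LT^{-t_0}h_a$. This series is a sum of $O_w(X)$ products of four factors:
\begin{enumerate}
\item an integer $c_{ij\bmm}$;
\item a polynomial $\beta_i(a+T)$;
\item a product of $L$ polynomials, each equal to $\kappa_a$ or to an entry of $\kappa_aM_a$;
\item an element of $\Q[[T]]$ from a finite list depending only on $w$.
\end{enumerate}
We bound the size of each of the four families modulo $T^{J+1}$. The first has size $O(X\sqrt\lambda)$ and the fourth has size $O_w(1)$.

For the second, put $T=Wz$, which changes the size by $O_w(1)$. Since $W\mid a$, the polynomial $\beta_i(a+Wz)$ is a product of at most $R$ integer-valued polynomials $\binom{a/W+z}{i_0}$ with $i_0\leq D$. Since $0\leq a/W\leq2D$, each of them has norm at most $(2D+1)^{i_0}/i_0!\leq e^{2D+1}$. By Lemma \ref{lemden} and \eqref{logJ}, the size is $O(\Delta\lambda)=O(X\sqrt\lambda)$.

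For the third, we use Lemma \ref{lembranch}(2), and apply Lemma \ref{lemden} to $L$ factors of degree at most $\lceil2CX/W\rceil$. The size is
\[
O\bigl(LXW^{-1}\log J\bigr)=O(w^4X/W)=O(X).
\]
Adding the four sizes proves the second assertion.
\end{proof}

\subsection{Divisibility}
The next lemma is the only place where we use the relation $F(\gamma)=0$. Let $a$ and $\xi$ be as in Lemma \ref{lemxi}. If $X/w<p\leq X$, then $a\leq2wp/W$. So for large $w$ we have $p>Ca$, $p\geq a$ and $p>D$. For large $X$ we also have $p\nmid W$, and hence $p+a\in\cN$.

\begin{lemma}\label{lemdiv}
If $X$ is large in terms of $w$, then $v_p(\xi)\geq k_{p+a}$ for every $p\in\cP$ with $X/w<p\leq X$.
\end{lemma}
\begin{proof}
Fix $w$ and suppose the contrary. Then there is an infinite set $\cQ\subset\cP$, and for each $p\in\cQ$ a choice of $X$, $P$ and $a$, for which the inequality fails. Put $n=p+a$. After shrinking $\cQ$ we may assume that $k=k_n$, $t_0$ and $t$ do not depend on $p$. We work in the ring $\Lambda=\Q_{\cQ\to\infty}$. Taylor's formula defines a ring homomorphism $\Q[[T]]\to\Lambda[[\tau]]$, $\psi\mapsto\psi(\p+\tau)$.

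The series $M_a(p+\tau)$ and the polynomials $\beta_i(n+\tau)$ have $p$-integral coefficients. The valuations of the entries of $U(n)=M_a(p)U(p+b)$ are bounded below. So is the valuation at $n$ of any fixed regular function on $B$, because $n\leq2p$. Hence each coefficient of $E_n(\tau)^{\pm1}$ defines a matrix over $\Lambda$. Likewise, for each $i$, the coordinates of $P_{n,i}$ in any fixed basis of $S_L$ define elements of $\Lambda$.

Consider the matrix over $\Lambda[[\tau]]$ given by
\begin{align*}
g(\tau)&:=E_n(\tau)^{-1}M_a(p+\tau)E_b(\p+\tau)\\
&\phantom{:}=\bigl[E_n(\tau)^{-1}M_a(p+\tau)E_{p+b}(\tau)\bigr]\cdot\bigl[E_{p+b}(\tau)^{-1}E_b(\p+\tau)\bigr].
\end{align*}
By \eqref{shift} and Lemma \ref{lemtors}, the first bracket lies in $G(\Q[[\tau]])$ for each $p$, and the second lies in $G(\Lambda[[\tau]])$. Thus $g(\tau)\in G(\Lambda[[\tau]])$. By \eqref{Mval}, $g(0)$ is the image of $\gamma$.

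Now substitute $T\mapsto\p+\tau$ and $g\mapsto g(\tau)$. The image of $F$ has constant term $F(\gamma)=0$, so it is divisible by $\tau$. By \eqref{cond}, the image of $\sum_iP_{n,i}\tau^i$ is divisible by $\tau^k$. In other words,
\begin{equation}\label{vanish}
P\bigl(n+\tau,\ M_a(p+\tau)E_b(\p+\tau)\bigr)\Big|_{T=\p+\tau}\in\tau^k\Lambda[[\tau]].
\end{equation}

Choose $N(p)\to\infty$ so slowly that the truncations of $E_b$ and of the $\phi_j$ modulo $T^{N(p)}$ are $p$-integral. Define $\tilde h\in\Z_p[[T]]$ in the same way as $h_a$, using these truncations. Then $\tilde h(p+\tau)$ represents the series \eqref{vanish}, and $\tilde h\equiv h_a$ modulo $T^{N(p)}$. For large $p$ we can therefore write
\[
\tilde h=T^{t_0+t}\omega(T),\qquad\omega\in\Z_p[[T]],\quad\omega(0)=\xi.
\]
Expand
\[
\omega(p+\tau)=(p+\tau)^{-t_0-t}\,\tilde h(p+\tau)=\sum_{i\geq0}\omega_i\tau^i,\qquad\omega_i\in\Z_p.
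\]
Since $t_0+t$ is fixed, \eqref{vanish} shows that $v_p(\omega_i)\to\infty$ for each $i<k$. Hence $\xi=\sum_i\omega_i(-p)^i$ is divisible by $p^k$ for all large $p\in\cQ$. This contradicts the choice of $\cQ$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thmain}]
The number $\kappa_a(0)$ is a non-zero integer. So by Lemma \ref{lemdiv}, the numerator of the non-zero rational number $\kappa_a(0)^L\xi$ is divisible by $p^{k_{p+a}}$ for every prime $p$ occurring in \eqref{manyprimes}. For these primes $k_{p+a}\geq X/(2p)$. Lemma \ref{lemxi} now gives
\[
\frac{\rho}2X\lambda\leq\sum_{p\in\cP,\ X/w<p\leq X}k_{p+a}\log p=O(X\sqrt\lambda).
\]
The implied constant does not depend on $w$, so this is false for large $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Choose an admissible system as in Lemma \ref{lemadm}. Let $\cQ_N$ be the set of primes $p$ for which some entry of $U(p)$ has valuation less than $-N$. As $U(b),\ldots,U(Z)$ has size $O(Z)$, the sum of $\log p$ over the primes $p\leq Z$ in $\cQ_N$ is $O(Z/N)$. Partial summation gives $\dens(\cQ_N)=O(1/N)$. For large $N$, the set $\cP\setminus\cQ_N$ therefore satisfies the hypotheses of Theorem \ref{thmain}. A non-trivial $K$-linear relation among the $(u_i(p))$ would remain valid on this set, contrary to Lemma \ref{lemnzd} and Theorem \ref{thmain}.
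\end{proof}

\begin{corollary}\label{corval}
Let $u_1,\ldots,u_m$ be $G$-sequences which are independent on progressions, with $v_p(u_i(p))$ bounded below. Suppose $(z_p)$ represents a non-trivial $K$-linear combination of the $(u_i(p))$ in $\Ai$. Then
\[
\lim_{N\to\infty}\dens\{p:v_p(z_p)\geq N\}=0.
\]
\end{corollary}
\begin{proof}
The sets $\cP_N=\{p:v_p(z_p)\geq N\}$ decrease with $N$. Suppose that they all have $\dens>\rho>0$. Choose $Z_N\to\infty$ such that the sum of $(\log p)/p$ over $\cP_N\cap[1,Z_N]$ is at least $\rho\log Z_N$, and let $\cP$ be the union of these finite sets. Then $\dens(\cP)\geq\rho$, and $\cP\setminus\cP_N$ is finite for every $N$. So $(z_p)$ vanishes in $\Q_{\cP\to\infty}$, contrary to Theorem \ref{thC}.
\end{proof}

\section{The MHS algebra}\label{secmhs}
In this section we apply Theorem \ref{thC} to multiple harmonic sums and binomial coefficients. Let $\bS=(\bs_1,\bs_2,\ldots)$ be a list of compositions, almost all empty, and let $\be=(e_2,e_3,\ldots)$ be a list of integers, almost all zero. Put
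\[
u_{\be,\bS}(n):=\prod_{r\geq2}\binom{rn}n^{e_r}\prod_{r\geq1}H_{rn-1}(\bs_r).
\]
The \emph{depth} of this sequence is the sum of the depths of the $\bs_r$. Independence statements for harmonic sums as sequences are well known (see for example \cite{AS}). We need one on progressions.

\begin{proposition}\label{propseq}
The sequences $u_{\be,\bS}$ are independent on progressions.
\end{proposition}
\begin{proof}
Suppose that $\sum c_{\be,\bS}(n)u_{\be,\bS}(n)=0$ for all large $n$ in a progression of difference $m$, with $c_{\be,\bS}\in\Q(x)$ not all zero. Choose the relation so that the largest depth $k$ occurring in it is minimal, and then so that the number of terms of depth $k$ is minimal. After a division we may assume that one term of depth $k$ is $u_{0,\bS_0}$, with coefficient $1$.

We have $u_{\be,\varnothing}(n+m)=\theta_\be(n)u_{\be,\varnothing}(n)$ for a rational function $\theta_\be$. Also
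\[
H_{r(n+m)-1}(s,\bt)=H_{rn-1}(s,\bt)+\psi_{r,s}(n)H_{rn-1}(\bt)+\ldots,\qquad\psi_{r,s}(x):=\sum_{i=0}^{rm-1}\frac1{(rx+i)^s},
\]
where the omitted terms have still lower depth and coefficients in $\Q(n)$. Replace $n$ by $n+m$ in the relation and subtract the original. The term $u_{0,\bS_0}$ cancels, so by minimality every coefficient of the result is zero.

For a term of depth $k$ with coefficient $c\neq0$, this says that $\theta_\be(x)=c(x)/c(x+m)$. Suppose $\be\neq0$, and let $r$ be maximal with $e_r\neq0$. The orders of $\theta_\be$ at the points of $-1/r+\Z$ add up to $me_r$, whereas those of $c(x)/c(x+m)$ add up to $0$. So $\be=0$, and $c$ is constant. In particular $k\geq1$.

Let $\bS'$ be obtained from $\bS_0$ by deleting the first entry of one of its non-empty compositions. The vanishing of the coefficient of $u_{0,\bS'}$ reads
\[
c_{0,\bS'}(x)-c_{0,\bS'}(x+m)=\sum_{r,s}c_{r,s}\,\psi_{r,s}(x).
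\]
Here $c_{r,s}\in\Q$ is the coefficient of the list obtained from $\bS'$ by prefixing $s$ to its $r$-th composition. One of these coefficients is $1$. Take a non-zero $c_{r,s}$ with $r$ maximal, and add up the coefficients of $(x-\alpha)^{-s}$, for $\alpha\in-1/r+\Z$, in the partial fraction expansions of both sides. We get $0=mr^{-s}c_{r,s}$, a contradiction.
\end{proof}

\begin{theorem}\label{thmhs}
The elements $(u_{\be,\bS}(p))$ with all $e_r\geq0$ are linearly independent over $K$ in $\Ai$, and in $\Q_{\cP\to\infty}$ whenever $\dens(\cP)>0$. Consequently:
\begin{enumerate}
\item the elements $\bigl(\binom{rp}p\bigr)$ for $r\geq2$ and $(H_{rp-1}(\bs))$ for $r\geq1$ and $\bs$ a Lyndon word are together algebraically independent over $K$;
\item the map $\per$ is injective on $\cB$.
\end{enumerate}
\end{theorem}
\begin{proof}
These $u_{\be,\bS}$ are $G$-sequences, and $v_p(u_{\be,\bS}(p))\geq-\sum_r|\bs_r|$ for large $p$. The first assertion follows from Theorem \ref{thC} and Proposition \ref{propseq}. It implies (1), because the series shuffle algebra is the polynomial algebra on the Lyndon words \cite{Hof}. It implies (2), because the $K$-linear map $\per$ takes the spanning family $\Ha(\bs)$ of $\cB$ to a linearly independent family.
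\end{proof}

\begin{corollary}
The Ap\'ery numbers $(a_p)\in\Ai$ are transcendental over $K$. The same holds for $(u(p))$ whenever $u$ is an integer $G$-sequence such that $|u(n)|^{1/n}$ tends to a limit greater than $1$.
\end{corollary}
\begin{proof}
The powers $1,u,u^2,\ldots$ have distinct exponential growth rates, so they are independent on progressions, and Theorem \ref{thC} applies. For the Ap\'ery numbers the limit is $(1+\sqrt2)^4$.
\end{proof}

\section{Galois theory of supercongruences}\label{secgalois}
In this section we prove Theorem \ref{thB}. As in \cite[\S5]{Ros}, the group $\GU(\Q)$ acts on $\cA((T))$ through the coefficients.

For a composition $\bs$ of depth $k$, let $w_\bs=e_0^{s_1-1}e_1\cdots e_0^{s_k-1}e_1$, a word in non-commuting variables $e_0,e_1$. Let $\Phi\in\cA\langle\langle e_0,e_1\rangle\rangle$ be the group-like series without linear terms whose coefficients satisfy $\Phi[w_\bs]=(-1)^k\za(\bs)$. The Galois action is given by Ihara's formula (\cite[\S5]{DG}, \cite[\S2]{Bro}): for each $g\in\GU(\Q)$ there is a group-like $f\in\Q\langle\langle e_0,e_1\rangle\rangle$ such that
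\[
g(\Phi)=f\cdot\Phi(e_0,\tilde e_1),\qquad\tilde e_1:=f^{-1}e_1f.
\]
Therefore $\Psi:=\Phi^{-1}e_1\Phi$ satisfies $g(\Psi)=\Psi(e_0,\tilde e_1)$.

Jarossay's form of \eqref{motmhs} is
\begin{equation}\label{adjoint}
(-1)^k\Ha(\bs)=\sum_{\ell\geq0}\Psi[e_0^\ell e_1w_\bs]\,T^\ell.
\end{equation}
To recover \eqref{motmhs}, split the word at each of its $k+1$ letters $e_1$. The coefficient of a word $v$ in $\Phi^{-1}$ is $(-1)^{|v|}$ times that of the reversed word in $\Phi$, and the final letters $e_0$ of the reversed word are removed by the shuffle relations.

\begin{proposition}\label{propstable}
For $g\in\GU(\Q)$, the series $g(\Ha(\bs))$ is a $\Q[[T]]$-linear combination of the $\Ha(\bt)$ with $|\bt|\leq|\bs|$.
\end{proposition}
\begin{proof}
Every word occurring in $\tilde e_1$ contains the letter $e_1$. So if $e_0^\ell e_1w_\bs$ occurs in $v(e_0,\tilde e_1)$ for a word $v$, then $v=e_0^je_1w_\bt$ with $j\leq\ell$ and $|\bt|\leq|\bs|$. The coefficient with which it occurs is that of $e_0^{\ell-j}e_1w_\bs$ in $\tilde e_1\,w_\bt(e_0,\tilde e_1)$. Call this number $c_{\bs,\bt,\ell-j}$. Then
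\[
\sum_{\ell\geq0}g(\Psi)[e_0^\ell e_1w_\bs]\,T^\ell=\sum_{|\bt|\leq|\bs|}\Bigl(\sum_{i\geq0}c_{\bs,\bt,i}T^i\Bigr)\Bigl(\sum_{j\geq0}\Psi[e_0^je_1w_\bt]\,T^j\Bigr),
\]
and the proposition follows from \eqref{adjoint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Proposition \ref{propstable} shows that $\cB$ is stable. By Theorem \ref{thmhs}, $\per$ is an isomorphism of $K$-algebras from $\cB$ onto the $K$-span of the $(H_{p-1}(\bs))$, and we transport the action along it. An element of $\GU(\Q)$ acting trivially on $\cB$ acts trivially on $\cA((T))$, by density. It is then the identity, because $\cA$ is the coordinate ring of $\GU$ by Brown's theorem \cite{Bro}.
\end{proof}

\begin{remark}
Each element of this span has exactly one motivic lift in $\cB$, so the procedure of \cite[\S5]{Ros} (lift, act, and apply $\per$) is unambiguous for $\GU(\Q)$ when lifts are taken in $\cB$. We have not shown that the action preserves congruences modulo a given power of $p$. That would follow from the filtered form of the period conjecture, which remains open.
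\end{remark}

\end{document}
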